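\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, bm}
\usepackage{natbib}
\usepackage[margin = 2.2cm]{geometry}
\usepackage{titlesec}
\titleformat*{\section}{\Large\bfseries\sffamily}
\titleformat*{\subsection}{\large\bfseries\sffamily}

\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\bar}{\overline}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\IND}{\mathrm{IND}}
\newcommand{\DIR}{\mathrm{DIR}}
\newcommand{\oP}{o_{\bbP}}
\newcommand{\OP}{O_{\bbP}}
\newcommand{\cC}{\mathcal{C}}

\numberwithin{equation}{section}
\allowdisplaybreaks[2]

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

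\title{Optimal Estimation of Direct and Spillover Effects with an Unknown Graphon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
This paper determines how accurately treatment effects can be estimated from a Bernoulli experiment with interference on a random graph, answering two questions of Li and Wager (2022).
Consider $n$ units linked through a bounded graphon with comparable degrees and edge density of order $\rho \gg (\log n)/n$.
We show that the minimax mean squared error for the indirect effect is of order $\rho \min\{\Lambda^2, n\rho\}$, where each neighbour can move a unit's outcome by at most $\Lambda \ge 1$ divided by that unit's degree.
One estimator attains this rate for all $\Lambda$, without low rank, smoothness of the graphon, or anonymity of interference.
When $\rho \to 0$ and responses are smooth, we also derive efficiency bounds for the direct and indirect effects and construct estimators that attain them, together with confidence intervals.
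The bound for the direct effect is the same as in the absence of interference.
The estimators build on neighbourhood smoothing, which adjusts for latent attributes by averaging over units with similar linking patterns.
\end{abstract}

\section{Introduction} \label{sec:introduction}

Many experiments are run on people who interact.
A vaccine protects the contacts of its recipient, a farmer passes advice on to friends, and a new feature of an online platform affects users who were never offered it.
In such experiments, one would like to learn both the \textit{direct} effect of a unit's own treatment and the \textit{indirect}, or spillover, effect of the treatments of others \citep{hudgens2008, aronow2017, savje2021, hu2022}.

The indirect effect is hard to estimate when units have many neighbours.
\citet{li2022} studied this problem for a network of $n$ units drawn from a \textit{graphon} with edge density of order $\rho$.
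They found that the natural unbiased estimator has variance of order $n\rho^2$, which diverges once degrees exceed $\sqrt n$.
Their principal component balancing estimator reduces the error to order $\sqrt\rho$ under three conditions: the graphon has finite rank, each outcome is a smooth function of the share of treated neighbours, and $\rho$ lies between $n^{-1/2+\varepsilon}$ and $n^{-\varepsilon}$.
They also proved that the usual estimators of the direct effect are $\sqrt n$-consistent, with a variance that is altered by interference.
Their concluding discussion leaves two questions open.
What is the optimal rate for the indirect effect?
Is there a tractable efficiency theory for the direct effect?

We answer both questions for bounded graphons.
First, we find the minimax rate for the indirect effect at every density $\rho \gg (\log n)/n$, over outcome classes that range from diffuse to unrestricted interference (Theorem \ref{thm:rate}).
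The rate $\sqrt\rho$ cannot be improved in the model of \citet{li2022}.
It remains attainable without their three conditions, provided that no neighbour has a disproportionate influence.
Second, for $\rho \to 0$, we obtain the optimal asymptotic variances for both effects (Theorems \ref{thm:clt} and \ref{thm:eff}).
These are in general strictly smaller than the variances in \citet{li2022}, even on an Erd\H{o}s--R\'enyi graph.
In particular, the contribution of interference to the variance for the direct effect can be removed entirely.

The route to efficiency comes from \citet{hoshino2024}, who study observational dyadic data.
Extending the neighbourhood smoothing method of \citet{zhang2017}, they adjust for an unobserved attribute without estimating it: they average inverse probability weighted outcomes over units whose rows of the adjacency matrix look alike.
Treatments are randomized in our problem, so latent attributes cause no bias.
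They do, however, make the exposures of similar units move together, and this is the source of the excess variance.
We apply their adjustment to the level of the outcome and to its slope in the exposure, and combine it with a version of the balancing step of \citet{li2022} that needs no rank.
After balancing, the smoother only has to be consistent, at an arbitrarily slow rate.
This is why the graphon can be any measurable function.

\textbf{Notation.}
Let $[n] = \{1, \dots, n\}$.
The symbol $\|\cdot\|$ stands for the Euclidean norm of a vector, the operator norm of a matrix, or the norm of $L^2[0,1]$.
For a matrix $Q$, the $i$-th row is $Q_{i\cdot}$, and the Frobenius norm and inner product are $\|Q\|_F$ and $\langle \cdot, \cdot \rangle$.
Positive constants $c$ and $C$ may change from line to line.
Unless stated otherwise, they depend only on $c_g$ and $p$ in Assumptions \ref{as:network} and \ref{as:experiment}.

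\section{Setup} \label{sec:setup}

\subsection{Network experiments}

We observe a symmetric adjacency matrix $A$ with zero diagonal, treatments $W \in \{0,1\}^n$, and outcomes $Y \in \mathbb R^n$.
Write $j \sim i$ if $A_{ij} = 1$, and let $N_i \equiv \sum_j A_{ij}$ and $N_{\max} \equiv \max_i N_i$.

\begin{assumption}[Network formation] \label{as:network}
For $i < j$, $A_{ij} = \bm 1\{U_{ij} \le \rho\, G(U_i, U_j)\}$, where the unobserved $U_i$ and $U_{ij}$ are independent and uniform on $[0,1]$.
The function $G: [0,1]^2 \to [0,1]$ is symmetric and measurable, with $g(u) \equiv \int_0^1 G(u,u')\,\mathrm du' \ge c_g > 0$.
The density $\rho = \rho_n \in (0,1]$ is such that $d \equiv n\rho$ satisfies $d/\log n \to \infty$.
\end{assumption}

Neither $G$ nor $\rho$ is known.
Graphons of infinite rank are allowed, such as logistic degree-heterogeneity models and the geometric model $G(u,u') = \bm 1\{|u-u'| \le r\}$.
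Let $P_{ij} \equiv \rho\, G(U_i,U_j)$ for $i \ne j$ and $P_{ii} \equiv 0$.
The probability that some unit is isolated tends to zero, and we ignore this event.

\begin{assumption}[Experiment] \label{as:experiment}
The observed outcome is $Y_i = Y_i(W)$.
The potential outcome $Y_i(w) \in [-1,1]$ depends on $w$ only through $w_i$ and $(w_j)_{j \sim i}$.
The treatments are IID $\mathrm{Bernoulli}(p)$ for a known $p \in (0,1)$, independently of the network, the latent variables, and the potential outcomes.
\end{assumption}

Put $Z_i \equiv W_i - p$, $v \equiv p(1-p)$, $p_1 \equiv p$, and $p_0 \equiv 1-p$.
With $M_{ij} \equiv A_{ij}/N_i$, the share of treated neighbours is $\bar W_i \equiv (MW)_i$, and $\bar Z_i \equiv \bar W_i - p = (MZ)_i$.
The operators $\bbE_W$ and $\Var_W$ integrate over $W$ alone.
For a function $F$ of $W$, let $D_jF \equiv F|_{W_j=1} - F|_{W_j=0}$.

\begin{definition}[Outcome classes] \label{def:class}
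Given $A$ and $\Lambda \in [1,\infty]$, let $\mathcal Y(\Lambda)$ be the set of all potential outcome schedules as in Assumption \ref{as:experiment} such that $|D_jY_i| \le \Lambda/N_i$ whenever $j \sim i$.
\end{definition}

\begin{example}[Anonymous interference] \label{ex:anonymous}
\citet{li2022} take $Y_i = f_i(W_i, \bar W_i)$, where $(U_i,f_i)$ are IID and $f_i$ has three bounded derivatives in its second argument.
Such outcomes belong to $\mathcal Y(\Lambda)$ as soon as each $f_i(a,\cdot)$ is $\Lambda$-Lipschitz.
\end{example}

\begin{example}[Unobserved tie strengths] \label{ex:ties}
Let $Y_i = f_i(W_i, \sum_j M_{ij}\gamma_{ij}W_j)$, with $f_i$ as above and unknown $\gamma_{ij} \in [0,1]$.
The exposure is now unobserved, but the outcomes still belong to $\mathcal Y(\Lambda)$.
\end{example}

\begin{example}[Unrestricted interference]
The class $\mathcal Y(\infty)$ allows any bounded response to the neighbours' treatments, including threshold rules.
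\end{example}

\subsection{Causal parameters}

Let $\bar Y_i(a) \equiv \bbE_W[Y_i \mid W_i = a]$.
Define $\Theta = (\theta_{ij})$ by $\theta_{ij} \equiv \bbE_W[D_jY_i]$ for $j \ne i$ and $\theta_{ii} \equiv 0$.
As in \citet{hu2022} and \citet{li2022}, the direct and indirect effects are
\begin{align*}
\bar\tau^{\DIR} \equiv \frac1n \sum_{i} \big\{\bar Y_i(1) - \bar Y_i(0)\big\},
\qquad
\bar\tau^{\IND} \equiv \frac1n \sum_{i}\sum_{j \ne i} \theta_{ij}.
\end{align*}
Their sum is the derivative of the expected average outcome with respect to $p$.
In Example \ref{ex:anonymous}, they converge to the population effects
\begin{align*}
\tau^{\DIR} \equiv \bbE[f_i(1,p) - f_i(0,p)],
\qquad
\tau^{\IND} \equiv \bbE[p_1 f_i'(1,p) + p_0 f_i'(0,p)],
\end{align*}
where primes denote derivatives in the second argument.

\section{Estimation} \label{sec:estimation}

\subsection{Estimation procedure}

The starting point is the following identity.

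\begin{proposition}[Characterization of the indirect effect] \label{prop:ind}
Under Assumption \ref{as:experiment}, if $B$ is a function of $A$ and has zero diagonal, then
\begin{align*}
\frac{1}{nv}\,\bbE_W[Y^\top BZ] = \bar\tau^{\IND} + \frac1n \langle B - A, \Theta\rangle.
\end{align*}
\end{proposition}

The choice $B = A$ gives the unbiased estimator, whose variance is large because $\|A\|$ is of order $d$.
We therefore remove the large eigenvalues of $A$.
Let $\Pi$ be the orthogonal projection onto the span of the eigenvectors of $A$ whose eigenvalues exceed $6\sqrt{N_{\max}}$ in absolute value.
From now on, set
\begin{align*}
\hat P \equiv A\Pi, \qquad B_{ij} \equiv (A_{ij} - \hat P_{ij})\,\bm 1\{i \ne j\}, \qquad X \equiv BZ.
\end{align*}

Next, we group similar units.
\citet{zhang2017} and \citet{hoshino2024} compare $i$ and $i'$ through the largest inner product of $A_{i\cdot} - A_{i'\cdot}$ with the row of a third unit.
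When $d \ll \sqrt n$, most pairs have no common neighbour, and a single third unit is uninformative.
We instead test against the combinations of rows that lie in the range of $\Pi$:
\begin{align*}
\mathrm{dist}(i,i') \equiv \max_{z = \Pi z,\ \|z\| \le 1} \Big| \sum_{l} (A_{il} - A_{i'l})z_l \Big| = \|\hat P_{i\cdot} - \hat P_{i'\cdot}\|.
\end{align*}
Let $K \equiv \lceil \min\{N_{\max}, n/N_{\max}\}^{1/4} \rceil$.
Assign each unit to the closest of the units $1,\dots,K$, breaking ties by index.
This partitions $[n]$ into at most $K$ non-empty \textit{cells}.
Let $H_{ii'} \equiv 1/|\cC|$ if $i$ and $i'$ lie in the same cell $\cC$, and $H_{ii'} \equiv 0$ otherwise.
Thus $H$ is an orthogonal projection.

The smoothed levels, the residuals, and the smoothed difference in slopes between the two treatment arms are
\begin{align*}
\hat\mu_i(a) \equiv \sum_{i'} H_{ii'} \frac{\bm 1\{W_{i'} = a\}Y_{i'}}{p_a},
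\qquad
\hat e_i \equiv Y_i - \hat\mu_i(W_i),
\qquad
\hat\xi_i \equiv \sum_{i'} H_{ii'} \frac{Z_{i'}X_{i'}Y_{i'}}{v^2}.
\end{align*}
With $\hat\psi_i \equiv \hat\mu_i(1) - \hat\mu_i(0) + Z_i\hat e_i/v$, our estimators are
\begin{align} \label{eq:estimators}
\hat\tau^{\IND} \equiv \frac{1}{nv}\sum_i X_i\hat e_i,
\qquad
\hat\tau^{\DIR} \equiv \frac1n \sum_i \big(\hat\psi_i - \hat\xi_i\bar Z_i\big).
\end{align}
The score $\hat\psi_i$ has the augmented inverse probability weighting form of \citet{robins1994}.
The term $\hat\xi_i\bar Z_i$ corrects for the fact that a whole cell may, by chance, be more or less exposed than intended.
Both estimators use only $(A,W,Y)$ and $p$, and their main computational cost is one eigendecomposition.

\begin{remark}[Origins of the ingredients]
Removing leading eigenvectors from the weights is due to \citet{li2022}.
The matrix $\hat P$ is the singular value thresholding estimator of \citet{chatterjee2015} and \citet{xu2018}.
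Conditioning on the function $G(U_i,\cdot)$ in place of $U_i$ appears in \citet{auerbach2022}, and Voronoi cells of a similarity distance appear in the theory of graph limits \citep{lovasz2012}.
\citet{aalipur2026} develop inference for edge probabilities based on neighbourhood smoothing.
\end{remark}

\subsection{Rate of convergence}

The first theorem is conditional on the realized network.

\begin{theorem}[Minimax rate] \label{thm:rate}
Under Assumptions \ref{as:network} and \ref{as:experiment}, the network has the following properties with probability tending to one, uniformly in $G$.
\begin{enumerate}
\item[(i)] For all $\Lambda \in [1,\infty]$,
\begin{align*}
c\,\rho\min\{\Lambda^2, n\rho\}
\le \inf_{\hat\tau}\sup_{\mathcal Y(\Lambda)} \bbE_W(\hat\tau - \bar\tau^{\IND})^2
\le \sup_{\mathcal Y(\Lambda)} \bbE_W(\hat\tau^{\IND} - \bar\tau^{\IND})^2
\le C\rho\min\{\Lambda^2, n\rho\}.
\end{align*}
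\item[(ii)] Consider the models $Y_i = \epsilon_i + h\bar Z_i$, where $|h| \le 1/2$ and the $\epsilon_i$ are IID with density $2\cos^2(\pi x)$ on $[-1/2,1/2]$, independent of the network.
Then $\bar\tau^{\IND} = \tau^{\IND} = h$, and $\inf_{\hat\tau}\sup_h \bbE[(\hat\tau - h)^2 \mid A] \ge c\rho$.
\end{enumerate}
The infima are over all estimators based on $(A,W,Y)$.
\end{theorem}

The models in (ii) are special cases of Example \ref{ex:anonymous}.
Hence $\sqrt\rho$ is the optimal rate for $\bar\tau^{\IND}$ in the model of \citet{li2022}, whatever the graphon, and no estimator is uniformly consistent on dense networks.
Part (i) shows that a limit on individual influence is what makes this rate possible.
Without such a limit, the risk $n\rho^2$ of the unbiased estimator is optimal.

\begin{remark}[Related results]
\citet{lu2024} use an eigenvector-based regression adjustment for the indirect effect when spillovers are additive.
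\citet{hayes2024} give lower bounds for the linear-in-means model that rest on the concentration of neighbourhood averages, and the elementary bound in (ii) uses the same phenomenon.
To our knowledge, neither the upper bound for general graphons and non-additive, non-anonymous interference nor the matching lower bound in (i) was previously known.
\end{remark}

\section{Efficient Inference} \label{sec:inference}

In this section, $G$ and $\Lambda < \infty$ are fixed and $\rho \to 0$.
For the indirect effect, we use the following condition.

\begin{assumption}[Smooth responses] \label{as:smooth}
(i) For distinct $j,k \sim i$, $|D_jY_i| \le \Lambda/N_i$ and $|D_jD_kY_i| \le \Lambda/N_i^2$.
(ii) There are $y_i(0), y_i(1) \in [-1,1]$ such that $n^{-1}\sum_i\{\bar Y_i(a) - y_i(a)\}^2 = \oP(1)$ for $a \in \{0,1\}$.
The vectors $(U_i,y_i(0),y_i(1))$ are IID with a fixed law and independent of $\{U_{ij}\}$.
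\end{assumption}

This covers Example \ref{ex:ties} when, for instance, $\gamma_{ij}$ is a fixed function of $(U_i,U_j)$.
For the direct effect, we keep the anonymity condition of \citet{li2022}.

\begin{assumption}[Anonymous interference] \label{as:anonymous}
$Y_i = f_i(W_i,\bar W_i)$, where $|f_i'|, |f_i''| \le \Lambda$, and the pairs $(U_i,f_i)$ are IID with a fixed law and independent of $\{U_{ij}\}$.
\end{assumption}

Assumption \ref{as:anonymous} implies Assumption \ref{as:smooth} with $y_i(a) = f_i(a,p)$, since Taylor's theorem gives $|\bar Y_i(a) - f_i(a,p)| \le \Lambda/N_i$.

Let $S_i \equiv G(U_i,\cdot) \in L^2[0,1]$ be the graphon slice of unit $i$, and define
\begin{align*}
\mu_i(a) \equiv \bbE[y_i(a) \mid S_i], \qquad e_i(a) \equiv y_i(a) - \mu_i(a), \qquad \sigma_a^2(S_i) \equiv \bbE[e_i(a)^2 \mid S_i].
\end{align*}
The relevant variances are
\begin{gather*}
V^{\IND} \equiv \frac{\bbE\big[g(U_i)\{p_1\sigma_1^2(S_i) + p_0\sigma_0^2(S_i)\}\big]}{v},
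\qquad
V^{\DIR} \equiv \frac{\bbE\big[\{p_0e_i(1) + p_1e_i(0)\}^2\big]}{v}, \\
V^* \equiv \bbE\left[\frac{\sigma_1^2(S_i)}{p_1} + \frac{\sigma_0^2(S_i)}{p_0}\right] + \Var[\mu_i(1) - \mu_i(0)]
= V^{\DIR} + \Var[y_i(1) - y_i(0)].
\end{gather*}
The last one is the bound of \citet{hahn1998} for an experiment without interference in which $S_i$ is an observed covariate.

\begin{theorem}[Asymptotic normality] \label{thm:clt}
Suppose that Assumptions \ref{as:network} -- \ref{as:smooth} hold and $\rho \to 0$.
\begin{enumerate}
\item[(i)] $\rho^{-1/2}(\hat\tau^{\IND} - \bar\tau^{\IND}) \overset{d}{\to} N(0,V^{\IND})$.
Moreover, $\hat s^2 \equiv (n^2v)^{-1}\sum_i N_i\hat e_i^2$ satisfies $\hat s^2/\rho \to V^{\IND}$ in probability.
\item[(ii)] Under Assumption \ref{as:anonymous}, $\sqrt n(\hat\tau^{\DIR} - \bar\tau^{\DIR}) \overset{d}{\to} N(0,V^{\DIR})$.
The sample variance of $\{\hat\psi_i\}$ converges in probability to $V^*$.
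\item[(iii)] Under Assumption \ref{as:anonymous} and $\sqrt n\rho \to \infty$,
$\rho^{-1/2}(\hat\tau^{\IND} - \tau^{\IND}) \overset{d}{\to} N(0,V^{\IND})$ and $\sqrt n(\hat\tau^{\DIR} - \tau^{\DIR}) \overset{d}{\to} N(0,V^*)$.
\end{enumerate}
\end{theorem}

When the variances are positive, $\hat\tau^{\IND} \pm z_{1-\alpha/2}\,\hat s$ is therefore an asymptotically exact confidence interval.
The analogous interval for the direct effect is conservative for $\bar\tau^{\DIR}$, and it is exact for $\tau^{\DIR}$ in case (iii).

To show that these variances are optimal, consider models satisfying Assumption \ref{as:anonymous} of the form
\begin{align} \label{eq:locscale}
f_i(a,x) = m(a,x,S_i) + \sigma_a(S_i)\,\epsilon_i.
\end{align}
Here $\sigma_0$ and $\sigma_1$ are positive, and $\epsilon_i$ is independent of $U_i$ with mean zero and variance one.
Its density $q$ is supported on a compact interval, on which it is smooth and positive.
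The graphon, the mean function, and the scale functions are otherwise arbitrary.

\begin{theorem}[Efficiency bounds] \label{thm:eff}
Suppose that Assumptions \ref{as:network} and \ref{as:experiment} hold, $\rho \to 0$, and the model $\bbP_{n,0}$ is given by \eqref{eq:locscale}.
Let $(\tau_n,r_n,V)$ be one of
\begin{align*}
(\bar\tau^{\IND},\rho^{-1/2},V^{\IND}), \quad (\tau^{\IND},\rho^{-1/2},V^{\IND}), \quad (\bar\tau^{\DIR},\sqrt n,V^{\DIR}), \quad (\tau^{\DIR},\sqrt n,V^*).
\end{align*}
There are graphon models $\bbP_{n,h}$, $h \in \mathbb R$, with anonymous interference and with data contiguous to $\bbP_{n,0}$, such that every sequence of estimators $\hat\tau_n$ satisfies
\begin{align} \label{eq:lam}
\sup_{I \subset \mathbb R,\ |I| < \infty}\ \liminf_{n \to \infty}\ \max_{h \in I}\ \bbE_{n,h}\,\ell\big(r_n(\hat\tau_n - \tau_n)\big) \ge \bbE\,\ell\big(N(0,V)\big)
\end{align}
for every bounded, even, Lipschitz loss $\ell \ge 0$ that is non-decreasing on $[0,\infty)$.
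In these models, $|f_i| \le 1$ and the first three derivatives of $f_i$ differ from those of $m$ by $o(1)$.
The estimators \eqref{eq:estimators} attain equality in \eqref{eq:lam}, provided that $\sqrt n\rho \to \infty$ in the two population cases.
\end{theorem}

\begin{remark}[Size of the improvement]
For $G \equiv 1$, the asymptotic variance of the balancing estimator of \citet{li2022} equals $V^{\IND} + 2(\tau^{\DIR})^2$.
That of the H\'ajek estimator of $\bar\tau^{\DIR}$ equals $V^{\DIR} + v\,(\bbE[f_i'(1,p) - f_i'(0,p)])^2$.
\citet{fan2025} reduce the variance for the direct effect by using observed covariates, and establish optimality within a class of regression-adjusted estimators.
Theorem \ref{thm:eff} applies to all estimators.
Its proof shows that the bounds remain valid if $U_1,\dots,U_n$ are revealed, so nothing is lost asymptotically by not observing them.
\end{remark}

\begin{remark}[What is not covered]
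\citet{li2022} allow some unbounded graphons, whereas ours are bounded.
The efficiency bounds are proved at the models \eqref{eq:locscale} and for $\rho \to 0$.
We do not determine the efficient variance for the direct effect on dense networks.
All the lower bounds concern the Bernoulli design.
\end{remark}

\begin{thebibliography}{99}
\bibitem[Aalipur and Kilby(2026)]{aalipur2026} Aalipur, B. and Kilby, R. (2026). Leave-one-out neighborhood smoothing for graphons: Berry--Esseen bounds and edge-wise confidence intervals. arXiv:2602.02319.
\bibitem[Aronow and Samii(2017)]{aronow2017} Aronow, P. M. and Samii, C. (2017). Estimating average causal effects under general interference, with application to a social network experiment. \textit{Annals of Applied Statistics}, 11, 1912--1947.
\bibitem[Auerbach(2022)]{auerbach2022} Auerbach, E. (2022). Identification and estimation of a partially linear regression model using network data. \textit{Econometrica}, 90, 347--365.
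\bibitem[Bandeira and van Handel(2016)]{bandeira2016} Bandeira, A. S. and van Handel, R. (2016). Sharp nonasymptotic bounds on the norm of random matrices with independent entries. \textit{Annals of Probability}, 44, 2479--2506.
\bibitem[Chatterjee(2015)]{chatterjee2015} Chatterjee, S. (2015). Matrix estimation by universal singular value thresholding. \textit{Annals of Statistics}, 43, 177--214.
\bibitem[Fan et al.(2025)]{fan2025} Fan, X., Leng, C. and Wu, W. (2025). Causal inference under interference: Regression adjustment and optimality. arXiv preprint.
\bibitem[Hahn(1998)]{hahn1998} Hahn, J. (1998). On the role of the propensity score in efficient semiparametric estimation of average treatment effects. \textit{Econometrica}, 66, 315--331.
\bibitem[Hayes and Levin(2024)]{hayes2024} Hayes, A. and Levin, K. (2024). Peer effects in the linear-in-means model may be inestimable even when identified. arXiv preprint.
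\bibitem[Hoshino and Yanagi(2024)]{hoshino2024} Hoshino, T. and Yanagi, T. (2024). Estimating dyadic treatment effects with unknown confounders. arXiv:2405.16547.
\bibitem[Hu et al.(2022)]{hu2022} Hu, Y., Li, S. and Wager, S. (2022). Average direct and indirect causal effects under interference. \textit{Biometrika}, 109, 1165--1172.
\bibitem[Hudgens and Halloran(2008)]{hudgens2008} Hudgens, M. G. and Halloran, M. E. (2008). Toward causal inference with interference. \textit{Journal of the American Statistical Association}, 103, 832--842.
\bibitem[Li and Wager(2022)]{li2022} Li, S. and Wager, S. (2022). Random graph asymptotics for treatment effect estimation under network interference. \textit{Annals of Statistics}, 50, 2334--2358.
\bibitem[Lov\'asz(2012)]{lovasz2012} Lov\'asz, L. (2012). \textit{Large Networks and Graph Limits}. American Mathematical Society.
\bibitem[Lu et al.(2024)]{lu2024} Lu, X., Li, H. and Liu, H. (2024). Estimation and inference of average treatment effects under heterogeneous additive treatment effect model. arXiv preprint.
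\bibitem[O'Donnell(2014)]{odonnell2014} O'Donnell, R. (2014). \textit{Analysis of Boolean Functions}. Cambridge University Press.
\bibitem[Robins et al.(1994)]{robins1994} Robins, J. M., Rotnitzky, A. and Zhao, L. P. (1994). Estimation of regression coefficients when some regressors are not always observed. \textit{Journal of the American Statistical Association}, 89, 846--866.
\bibitem[van der Vaart and Wellner(1996)]{vdv1996} van der Vaart, A. W. and Wellner, J. A. (1996). \textit{Weak Convergence and Empirical Processes}. Springer.
\bibitem[Xu(2018)]{xu2018} Xu, J. (2018). Rates of convergence of spectral methods for graphon estimation. \textit{Proceedings of the 35th International Conference on Machine Learning}.
\bibitem[Zhang et al.(2017)]{zhang2017} Zhang, Y., Levina, E. and Zhu, J. (2017). Estimating network edge probabilities by neighbourhood smoothing. \textit{Biometrika}, 104, 771--783.
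\end{thebibliography}

\appendix

\section{Proofs} \label{sec:proofs}

Write $\|F\|_{L^k} \equiv (\bbE_W|F|^k)^{1/k}$.
We use the identity $Z_i^2 = v + (1-2p)Z_i$ and four standard facts about functions of $W$.
\begin{enumerate}
\item[(F1)] $\Var_W F \le v\sum_j\|D_jF\|_{L^2}^2$ (the Efron--Stein inequality).
\item[(F2)] $\|F - \bbE_WF\|_{L^4}^2 \le C\sum_j\sup|D_jF|^2$ (from McDiarmid's inequality).
\item[(F3)] $\|F\|_{L^4} \le C\|F\|_{L^2}$ for polynomials of degree at most two \citep[Chapter 10]{odonnell2014}.
\item[(F4)] A sum $\sum c_{i_1 \cdots i_k}Z_{i_1}\cdots Z_{i_k}$ over distinct indices has mean zero and variance at most $k!\sum c_{i_1\cdots i_k}^2$.
Consequently, $\Var_W(Z^\top QZ) \le C\|Q\|_F^2$ for any fixed matrix $Q$.
\end{enumerate}

\subsection{Proof of Proposition \ref{prop:ind}}

Integrating over $W_j$ first gives $\bbE_W[Z_jY_i] = v\theta_{ij}$ for $j \ne i$.
Thus $\bbE_W[Y^\top BZ] = v\langle B,\Theta\rangle$.
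Since $\theta_{ij} = 0$ unless $j \sim i$, we have $\langle A,\Theta\rangle = n\bar\tau^{\IND}$.
\qed

\subsection{Proof of Theorem \ref{thm:rate}}

We work on the event of Lemma \ref{lem:graph} below.
On this event,
\begin{align} \label{eq:basic}
cd \le N_i \le 2d, \qquad \|M\| \le C, \qquad \|B - A\|_F \le \|\hat P\|_F \le 9d.
\end{align}
The bound on $\|M\|$ holds because the row and column sums of $M$ are bounded.

\medskip\noindent\textit{Upper bound in (i).}
Let $\mu^*(a) \equiv \bbE_W\hat\mu(a) = H\bar Y(a)$.
A subscript $\cC$ denotes the common value of a vector on the cell $\cC$.
With $T_\cC(a) \equiv \sum_{i \in \cC}\bm 1\{W_i = a\}X_i$, we have
\begin{align} \label{eq:decomp}
nv\,\hat\tau^{\IND} = Y^\top X - \sum_{\cC,a}\hat\mu_\cC(a)T_\cC(a) = Y^\top X - \sum_i\mu_i^*(W_i)X_i - J,
\end{align}
where $J \equiv \sum_{\cC,a}\{\hat\mu_\cC(a) - \mu_\cC^*(a)\}T_\cC(a)$.
Because $B_{ii} = 0$, the variable $X_i$ is centred and independent of $W_i$.
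Hence $T_\cC(a)$ and $\sum_i\mu_i^*(W_i)X_i$ are centred, and Lemma \ref{lem:variance} and (F3) give
\begin{align} \label{eq:T}
\|T_\cC(a)\|_{L^4} \le C\sqrt{d|\cC|}, \qquad \Big\|\sum_i\mu_i^*(W_i)X_i\Big\|_{L^2} \le C\sqrt{nd}.
\end{align}

First, suppose that $\Lambda < \infty$.
We have
\begin{align*}
\Big|D_j\sum_{i \in \cC}\bm 1\{W_i = a\}Y_i\Big| \le \bm 1\{j \in \cC\} + \Lambda\sum_{i \in \cC}M_{ij}.
\end{align*}
Since $\|M\| \le C$, the squares of these bounds sum over $j$ to at most $C\Lambda^2|\cC|$.
By (F2), H\"older's inequality, and \eqref{eq:T},
\begin{align} \label{eq:plugin}
\|\hat\mu_\cC(a) - \mu_\cC^*(a)\|_{L^4} \le C\Lambda|\cC|^{-1/2}, \qquad \|J\|_{L^2} \le CK\Lambda\sqrt d.
\end{align}
Lemma \ref{lem:variance} with $\ell_i = \Lambda$ gives $\Var_W(Y^\top X) \le C\Lambda^2nd$.
By Proposition \ref{prop:ind} and $\|\Theta\|_F^2 \le \Lambda^2\sum_iN_i^{-1}$,
\begin{align*}
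\big|\bbE_W[Y^\top X] - nv\bar\tau^{\IND}\big| \le \|\hat P\|_F\|\Theta\|_F \le C\Lambda\sqrt{nd}.
\end{align*}
As $K \le C\sqrt n$, the second form of \eqref{eq:decomp} yields $\bbE_W(\hat\tau^{\IND} - \bar\tau^{\IND})^2 \le C\Lambda^2d/n$.

Next, we prove the bound $Cd^2/n$ for all $\Lambda$.
The function $F_i \equiv Y_i(AZ)_i$ depends only on the treatments of $i$ and its neighbours.
Expand each $F_i$ in the orthogonal monomials $\prod_{j \in \mathcal J}Z_j$.
A non-empty set $\mathcal J$ occurs in at most $N_{\max}+1$ of these expansions, so the Cauchy--Schwarz inequality gives
\begin{align*}
\|Y^\top AZ - nv\bar\tau^{\IND}\|_{L^2}^2 = \Var_W\sum_iF_i \le (N_{\max}+1)\sum_i\|F_i\|_{L^2}^2 \le Cnd^2.
\end{align*}
Also, $\|Y^\top(B-A)Z\|_{L^2}^2 \le n\,\bbE_W\|(B-A)Z\|^2 \le Cnd^2$.
Finally, $|\hat\mu_\cC(a)| \le C$, \eqref{eq:T}, and $K \le Cd$ show that $\sum_{\cC,a}\hat\mu_\cC(a)T_\cC(a)$ has $L^2$ norm at most $C\sqrt{Knd} \le C\sqrt n\,d$.
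The first form of \eqref{eq:decomp} completes the upper bound.

\medskip\noindent\textit{Lower bound in (i).}
We construct two families of schedules that generate the same data.
For $s \in \{-1,1\}^n$, let $s^W$ have entries $s_j(2W_j-1)$.
Put
\begin{align*}
x_i \equiv \frac{(AZ)_i}{\sqrt{N_i}}, \qquad q_i(s) \equiv \sin\frac{(As)_i}{\sqrt{N_i}}, \qquad \alpha \equiv \min\Big\{1, \frac{\Lambda}{3\sqrt{N_{\max}}}\Big\},
\end{align*}
and define
\begin{align*}
Y_i^{0,s}(W) \equiv \alpha\sin(x_i)\,q_i(s), \qquad Y_i^{1,s}(W) \equiv \alpha\sin(x_i)\,q_i(s^W).
\end{align*}
Both satisfy $|D_jY_i| \le 3\alpha/\sqrt{N_i} \le \Lambda/N_i$ for $j \sim i$, so they belong to $\mathcal Y(\Lambda)$.
Call their indirect effects $\tau_0(s)$ and $\tau_1(s)$.

Draw $s$ uniformly and independently of $W$.
Then $s^W$ is also uniform and independent of $W$.
The data produced by the schedule indexed by $(1,s)$ coincide with those produced by the schedule indexed by $(0,s^W)$.
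Since $\tau_1(s)$ does not depend on $W$, any estimator with maximal risk $\mathcal R$ satisfies
\begin{align*}
2\mathcal R
\ge \bbE\{\hat\tau - \tau_1(s)\}^2 + \bbE\{\hat\tau - \tau_0(s^W)\}^2
\ge \tfrac12\bbE\{\tau_0(s^W) - \tau_1(s)\}^2
\ge \tfrac12\bbE_s\Var_W\tau_0(s^W).
\end{align*}
Write $\tau_0(s) = \sum_{\mathcal J}c_{\mathcal J}\prod_{j \in \mathcal J}s_j$.
Orthonormality in $s$ gives
\begin{align*}
\bbE_s\Var_W\tau_0(s^W) = \sum_{\mathcal J}c_{\mathcal J}^2\Var_W\prod_{j \in \mathcal J}(2W_j-1) \ge 4v\sum_jc_{\{j\}}^2.
\end{align*}

It remains to bound $c_{\{j\}} = \bbE_s[s_j\tau_0(s)]$ from below.
For $j \sim i$,
\begin{align*}
\bbE_W[D_j\sin x_i] &= \frac{1}{\sqrt{N_i}}\int_{-p}^{1-p}\bbE_W\cos\frac{z + \sum_{l \sim i,\, l \ne j}Z_l}{\sqrt{N_i}}\,\mathrm dz, \\
\bbE_s[s_jq_i(s)] &= \frac{1}{2\sqrt{N_i}}\int_{-1}^{1}\bbE_s\cos\frac{z + \sum_{l \sim i,\, l \ne j}s_l}{\sqrt{N_i}}\,\mathrm dz.
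\end{align*}
The argument of each cosine has second moment at most one.
Since $\cos x \ge 1 - x^2/2$, both expressions are at least $1/(2\sqrt{N_i})$.
Therefore $\tau_0(s) = (\alpha/n)\sum_i\beta_iq_i(s)$ with $\beta_i \ge \sqrt{N_i}/2$, and $c_{\{j\}} \ge \alpha N_j/(4n)$.
It follows that $\mathcal R \ge c\,\alpha^2d^2/n \ge c\,\rho\min\{\Lambda^2,d\}$.

\medskip\noindent\textit{Part (ii).}
The values of the two effects are immediate.
The square root of the error density is absolutely continuous, and its derivative has $L^2$ norm $\pi$.
Thus the squared Hellinger distance between this density and its shift by $t$ is at most $\pi^2t^2$.
By subadditivity over $i$ given $W$, the squared Hellinger distance between the laws of $(W,Y)$ at $0$ and at $h$ is at most
\begin{align*}
\pi^2h^2\sum_i\bbE_W\bar Z_i^2 \le Ch^2/\rho.
\end{align*}
Take $h$ to be a small constant multiple of $\sqrt\rho$ and apply Le Cam's two-point method.
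\qed

\bigskip

The following two lemmas were used above.
Let $d_i \equiv \sum_jP_{ij}$.

\begin{lemma} \label{lem:graph}
Under Assumption \ref{as:network}, there is a sequence $\eta_n \to 0$ such that, with probability tending to one uniformly in $G$,
\begin{align*}
\max_i\big\{|N_i/d - g(U_i)| + |d_i/d - g(U_i)|\big\} \le \eta_n,
\qquad \|A - P\| \le 3\sqrt{N_{\max}},
\qquad \|\hat P\|_F \le 9d.
\end{align*}
If $G$ is fixed, then also $\|\hat P - P\|_F = \oP(d)$.
\end{lemma}

\begin{proof}
Apply Hoeffding's inequality to $d_i$ given $U_i$, and Bernstein's inequality to $N_i$ given $U_1,\dots,U_n$.
A union bound gives the first claim with $\eta_n = C\sqrt{(\log n)/d}$.

We next use Corollary 3.12 and Remark 3.13 of \citet{bandeira2016}.
Let $E$ be a symmetric $n \times n$ matrix with independent centred entries bounded by one, and let $\sigma^2 = \max_i\sum_j\bbE E_{ij}^2$.
Then $\bbP(\|E\| \ge 2.9\sigma + t) \le ne^{-t^2/C}$.
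Apply this to $E = A - P$ given $U_1,\dots,U_n$, with $t = 0.05\max_i\sqrt{d_i}$.
Since $\sigma^2 \le \max_id_i = (1+o(1))N_{\max}$, the second claim follows.

The rest is the usual analysis of thresholding \citep{xu2018}.
Put $\lambda \equiv 3\sqrt{N_{\max}}$, and let $s_k$ be the singular values of $P$.
Let $P^*$ retain the $k^*$ eigenvalues of $P$ whose absolute values exceed $\lambda$.
By Weyl's inequality, $\operatorname{rank}\hat P \le k^*$.
Moreover,
\begin{align*}
\|\hat P - P^*\| \le \|\hat P - A\| + \|A - P\| + \|P - P^*\| \le 4\lambda.
\end{align*}
Hence $\|\hat P - P^*\|_F^2 \le 32k^*\lambda^2$, and
\begin{align} \label{eq:usvt}
\|\hat P - P\|_F^2 \le 64\sum_k\min\{s_k^2,\lambda^2\}.
\end{align}
As $\|P\|_F \le d$, we obtain $\|\hat P\|_F \le 9d$.

For fixed $G$, let $G_r$ be its average over the squares of the regular $r \times r$ grid, so that $G_r \to G$ in $L^2$.
The matrix $P^{(r)} \equiv (\rho\,G_r(U_i,U_j))$ has rank at most $r$, and
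\begin{align*}
\bbE\|P - P^{(r)}\|_F^2 \le d^2\iint(G - G_r)^2 + n\rho^2.
\end{align*}
The sum in \eqref{eq:usvt} is at most $r\lambda^2 + \|P - P^{(r)}\|_F^2$.
Divide by $d^2$, let $n \to \infty$, and then let $r \to \infty$.
\end{proof}

\begin{lemma} \label{lem:variance}
Let $u_1,\dots,u_n$ be functions of $W$ such that $\|u_i\|_{L^4} \le \ell_i$ and $\|D_ju_i\|_{L^4} \le \ell_iA_{ij}/N_i$ for $j \ne i$.
Then
\begin{align*}
\Var_W(u^\top X) \le CN_{\max}\sum_i\ell_i^2.
\end{align*}
\end{lemma}

\begin{proof}
The matrix $B$ is $A(I-\Pi)$ with its diagonal removed.
Hence $\|B\| \le 12\sqrt{N_{\max}}$ and $\|B_{i\cdot}\| \le \sqrt{N_i}$.
Let $X_i^{(j)}$ be the value of $X_i$ after flipping $W_j$.
By (F2), $\|X_i^{(j)}\|_{L^4} \le C\sqrt{N_i}$.
Checking the cases $W_j = 0$ and $W_j = 1$ separately gives
\begin{align*}
D_j(u^\top X) = (B^\top u)_j + X_j^{(j)}D_ju_j + \sum_{i \sim j}X_i^{(j)}D_ju_i.
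\end{align*}
Since both values of $W_j$ have probability at least $\min\{p_0,p_1\}$, we have $\|D_ju_j\|_{L^4} \le C\ell_j$.
Thus, by (F1) and H\"older's inequality,
\begin{align*}
\Var_W(u^\top X) \le C\|B\|^2\sum_i\ell_i^2 + C\sum_jN_j\ell_j^2 + C\sum_j\Big(\sum_{i \sim j}\frac{\ell_i}{\sqrt{N_i}}\Big)^2.
\end{align*}
The last sum is at most $N_{\max}\sum_j\sum_{i \sim j}\ell_i^2/N_i = N_{\max}\sum_i\ell_i^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:clt}}

Constants may now depend on $\Lambda$.
We again work on the event of Lemma \ref{lem:graph}, where $K \to \infty$ and $K \le C\rho^{-1/4}$.

\medskip\noindent\textit{Preliminaries.}
Let $(\lambda_k,\varphi_k)$ be the eigenpairs of the integral operator of $G$ with $\lambda_k \ne 0$.
Then
\begin{align*}
G(U_i,U_j) = \sum_k\lambda_k^{-1}\langle S_i,\varphi_k\rangle\langle S_j,\varphi_k\rangle
\end{align*}
in mean square, so $A$ is almost surely a function of $\{S_i\}$ and $\{U_{ij}\}$.
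Let $\mathcal G$ be the $\sigma$-field generated by $\{S_i\}$, $A$, and $W$.
Given $\mathcal G$, the pairs $(e_i(0),e_i(1))$ are therefore independent and centred, with variances $\sigma_a^2(S_i)$.
In particular, $\bbE[\|He(a)\|^2 \mid \mathcal G] \le K$.

Define
\begin{align*}
\delta(a) \equiv \bar Y(a) - \mu^*(a) - e(a) = (I-H)\{\bar Y(a) - y(a)\} + (I-H)\mu(a) - He(a).
\end{align*}
This vector does not depend on $W$.
Assumption \ref{as:smooth}(ii) and Lemma \ref{lem:smoothing}(i) below give
\begin{align} \label{eq:delta}
\|\delta(a)\|^2 = \oP(n).
\end{align}

Let $\xi_{ij} \equiv \bbE_W[D_iD_jY_i]$ for $j \ne i$ and $\xi_{ii} \equiv 0$, so that $|\xi_{ij}| \le 2\Lambda A_{ij}/N_i$.
Define $\phi_i$ and $R_i$ by
\begin{align} \label{eq:phi}
\phi_i \equiv Y_i - \bar Y_i(W_i) = \sum_j(\theta_{ij} + Z_i\xi_{ij})Z_j + R_i.
\end{align}
Then $\bbE_W[R_i \mid W_i] = 0$, and $D_jR_i = D_jY_i - \bbE_W[D_jY_i \mid W_i]$ for $j \ne i$.
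Applying (F2) given $W_i$ and using Assumption \ref{as:smooth}(i), we obtain
\begin{align} \label{eq:R}
\|\phi_i\|_{L^4} + \|R_i\|_{L^4} \le CN_i^{-1/2}, \qquad \|D_jR_i\|_{L^4} \le CA_{ij}N_i^{-3/2} \quad (j \ne i).
\end{align}
The residual can be written as
\begin{align} \label{eq:residual}
\hat e_i = e_i(W_i) + \delta_i(W_i) - \{\hat\mu_i(W_i) - \mu_i^*(W_i)\} + \phi_i.
\end{align}
By \eqref{eq:plugin}, $\bbE_W\|\hat\mu(a) - \mu^*(a)\|^2 \le CK$.
Together with \eqref{eq:delta}, \eqref{eq:R}, and Assumption \ref{as:smooth}(ii), this gives
\begin{align} \label{eq:consistent}
\|\hat\mu(a) - \mu(a)\|^2 = \oP(n), \qquad \sum_i\{\hat e_i - e_i(W_i)\}^2 = \oP(n).
\end{align}

\medskip\noindent\textit{Part (i).}
By \eqref{eq:residual},
\begin{align} \label{eq:four}
nv\,\hat\tau^{\IND} = \sum_iX_ie_i(W_i) + \sum_iX_i\delta_i(W_i) - J + \sum_iX_i\phi_i.
\end{align}
The second term is centred, and it is $\oP(\sqrt{nd})$ by Lemma \ref{lem:variance} and \eqref{eq:delta}.
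By \eqref{eq:plugin}, $J = \oP(\sqrt{nd})$ as well.

By Proposition \ref{prop:ind}, the last term has design mean $nv\bar\tau^{\IND} - v\langle\hat P,\Theta\rangle$.
Lemma \ref{lem:graph} and $\rho \to 0$ give
\begin{align*}
|\langle\hat P,\Theta\rangle| \le \|\hat P - P\|_F\|\Theta\|_F + \rho\sum_{i,j}|\theta_{ij}| \le \oP(d)\sqrt{n/d} + \Lambda d = \oP(\sqrt{nd}).
\end{align*}
To bound its variance, use \eqref{eq:phi} to write
\begin{align*}
\sum_iX_i\phi_i = Z^\top B^\top\Theta Z + \sum_{i,j,k}B_{ij}\xi_{ik}Z_iZ_jZ_k + \sum_iX_iR_i.
\end{align*}
The first summand has variance at most $C\|B\|^2\|\Theta\|_F^2 \le Cn$.
In the second, only indices $j,k \ne i$ contribute.
Replace $Z_j^2$ by $v + (1-2p)Z_j$ in the terms with $j = k$.
Then (F4) bounds its variance by
\begin{align*}
C\sum_{i,j,k}B_{ij}^2\xi_{ik}^2 + C\sum_i\Big(\sum_jB_{ij}\xi_{ij}\Big)^2 \le C\sum_i\|B_{i\cdot}\|^2\sum_k\xi_{ik}^2 \le Cn.
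\end{align*}
The third summand has variance at most $Cn$ by Lemma \ref{lem:variance} and \eqref{eq:R}.
Hence the last term of \eqref{eq:four} equals $nv\bar\tau^{\IND} + \oP(\sqrt{nd})$.

In the first term of \eqref{eq:four}, replace $X$ by $AZ$.
The resulting error has second moment at most $\|(B-A)Z\|^2 = \OP(d^2) = \oP(nd)$ given $\mathcal G$.
We have shown that
\begin{align} \label{eq:expind}
\rho^{-1/2}(\hat\tau^{\IND} - \bar\tau^{\IND}) = \frac{1}{v\sqrt{nd}}\sum_i(AZ)_i\,e_i(W_i) + \oP(1).
\end{align}
Given $\mathcal G$, the leading term is a sum of independent centred variables with total variance
\begin{align} \label{eq:Qn}
Q_n \equiv \frac{1}{v^2nd}\sum_i(AZ)_i^2\,\sigma_{W_i}^2(S_i).
\end{align}
By Lemma \ref{lem:graph} and the law of large numbers,
\begin{align*}
\bbE_WQ_n = \frac{1}{vnd}\sum_iN_i\{p_1\sigma_1^2(S_i) + p_0\sigma_0^2(S_i)\} = V^{\IND} + \oP(1).
\end{align*}
Also, $\|D_jQ_n\|_{L^2} \le C(d + d^{3/2})/(nd)$, so (F1) gives $\Var_WQ_n \le C\rho$.
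Thus $Q_n \to V^{\IND}$ in probability.
The conditional fourth moments of the summands add up to at most $C\sum_i(AZ)_i^4/(nd)^2 = \OP(1/n)$.
Lyapunov's theorem, applied given $\mathcal G$, proves the normal limit.
The claim about $\hat s^2$ follows from \eqref{eq:consistent}, Lemma \ref{lem:graph}, and the law of large numbers.

\medskip\noindent\textit{Part (ii).}
Every function $u$ on $\{0,1\}$ satisfies
\begin{align} \label{eq:aipw}
Z_iu(W_i)/v - \{u(1) - u(0)\} = Z_i\{p_0u(1) + p_1u(0)\}/v.
\end{align}
Apply this with $u = \bar Y_i - \hat\mu_i = e_i + \delta_i - (\hat\mu_i - \mu_i^*)$ and sum over $i$.
The contribution of $\delta$ is $\oP(\sqrt n)$ by \eqref{eq:delta}.
Since $\|\sum_{i \in \cC}Z_i\|_{L^2} \le \sqrt{|\cC|}$, \eqref{eq:plugin} shows that the contribution of $\hat\mu - \mu^*$ has $L^1$ norm at most $CK$.
Therefore,
\begin{align} \label{eq:dirdecomp}
n(\hat\tau^{\DIR} - \bar\tau^{\DIR}) = \frac1v\sum_iZ_i\{p_0e_i(1) + p_1e_i(0)\} + \frac1v\sum_iZ_i\phi_i - \hat\xi^\top MZ + \oP(\sqrt n).
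\end{align}
We show that the second and third terms cancel up to $\oP(\sqrt n)$.

Anonymity implies that $\xi_{ij} = \xi_iM_{ij}$ for some $|\xi_i| \le 2\Lambda$.
Let $\xi \equiv (\xi_1,\dots,\xi_n)^\top$.
By \eqref{eq:phi},
\begin{align*}
\sum_iZ_i\phi_i = v\,\xi^\top MZ + \sum_{i \ne j}\{\theta_{ij} + (1-2p)\xi_{ij}\}Z_iZ_j + \sum_iZ_iR_i.
\end{align*}
The last two sums are centred and have variance at most $Cn/d$.
For the first of them, this is (F4).
For the second, it follows from (F1), because \eqref{eq:R} gives $\|D_j\sum_iZ_iR_i\|_{L^2} \le Cd^{-1/2}$.
It remains to prove that $(\xi - \hat\xi)^\top MZ = \oP(\sqrt n)$.

Since $\bbE_W[Z_iZ_jY_i] = v^2\xi_{ij}$ for $j \ne i$, we have
\begin{align*}
\xi^* \equiv \bbE_W\hat\xi = H(\xi - b), \qquad b_i \equiv \sum_j\hat P_{ij}\xi_{ij}, \qquad \|b\|^2 \le C\|\hat P\|_F^2/d \le Cd.
\end{align*}
By Lemma \ref{lem:smoothing}(ii),
\begin{align*}
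\|(\xi - \xi^*)^\top MZ\|_{L^2}^2 \le 2\|(I-H)M\|^2\|\xi\|^2 + 2\|M\|^2\|b\|^2 = \oP(n).
\end{align*}
Lemma \ref{lem:variance} with $u_i = Z_iY_i\bm 1\{i \in \cC\}$ gives $\Var_W\hat\xi_\cC \le Cd/|\cC|$.
Also, $\|\sum_{i \in \cC}\bar Z_i\|_{L^2} \le C\sqrt{|\cC|}$.
Summing over the cells yields
\begin{align*}
\|(\hat\xi - \xi^*)^\top MZ\|_{L^1} \le CK\sqrt d \le C\rho^{1/4}\sqrt n.
\end{align*}
Thus \eqref{eq:dirdecomp} reduces to
\begin{align} \label{eq:expdir}
\sqrt n(\hat\tau^{\DIR} - \bar\tau^{\DIR}) = \frac{1}{v\sqrt n}\sum_iZ_i\{p_0e_i(1) + p_1e_i(0)\} + \oP(1).
\end{align}
The summands are IID, which gives the normal limit.
Let $\psi_i \equiv \mu_i(1) - \mu_i(0) + Z_ie_i(W_i)/v$.
These variables are IID with mean $\tau^{\DIR}$ and variance $V^*$.
By \eqref{eq:consistent}, $\sum_i(\hat\psi_i - \psi_i)^2 = \oP(n)$, which proves the claim about the sample variance.

\medskip\noindent\textit{Part (iii).}
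By Taylor's theorem, $\sum_j\theta_{ij} = p_1f_i'(1,p) + p_0f_i'(0,p) + O(d^{-1/2})$.
Hence $\bar\tau^{\IND} - \tau^{\IND} = \OP(d^{-1/2})$, which is $\oP(\sqrt\rho)$ when $\sqrt n\rho \to \infty$.
Similarly, $\bar\tau^{\DIR} = n^{-1}\sum_i\{y_i(1) - y_i(0)\} + O(1/d)$.
Combining this with \eqref{eq:expdir} and \eqref{eq:aipw} gives
\begin{align} \label{eq:exppop}
\sqrt n(\hat\tau^{\DIR} - \tau^{\DIR}) = \frac{1}{\sqrt n}\sum_i(\psi_i - \tau^{\DIR}) + \oP(1),
\end{align}
and the central limit theorem applies.
\qed

\bigskip

The next lemma contains the two properties of neighbourhood smoothing that were needed.

\begin{lemma} \label{lem:smoothing}
Suppose that Assumption \ref{as:network} holds, $G$ is fixed, and $\rho \to 0$.
(i) If $u_i = u(S_i)$ for a fixed bounded measurable function $u$, then $\|(I-H)u\|^2 = \oP(n)$.
(ii) $\|(I-H)M\| = \oP(1)$.
\end{lemma}

\begin{proof}
Every matrix $Q$ with $n$ rows satisfies
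\begin{align} \label{eq:within}
\|(I-H)Q\|_F^2 = \frac12\sum_{i,i'}H_{ii'}\|Q_{i\cdot} - Q_{i'\cdot}\|^2.
\end{align}
Hoeffding's inequality given $(U_i,U_{i'})$ and a union bound show that
\begin{align} \label{eq:slices}
\max_{i,i'}\left|\frac{\|P_{i\cdot} - P_{i'\cdot}\|^2}{n\rho^2} - \|S_i - S_{i'}\|^2\right| = \oP(1).
\end{align}

Fix an integer $K_0$, so that $K \ge K_0$ with probability tending to one.
The mean of a cell minimizes the sum of squared distances within it.
Thus
\begin{align*}
\|(I-H)\hat P\|_F^2
&\le \sum_i\min_{k \le K_0}\|\hat P_{i\cdot} - \hat P_{k\cdot}\|^2 \\
&\le 3\|\hat P - P\|_F^2 + 3n\sum_{k \le K_0}\|\hat P_{k\cdot} - P_{k\cdot}\|^2 + 3\sum_i\min_{k \le K_0}\|P_{i\cdot} - P_{k\cdot}\|^2.
\end{align*}
The first term is $\oP(d^2)$ by Lemma \ref{lem:graph}.
So is the second, because the row norms of $\hat P - P$ are exchangeable and hence $n\|\hat P_{k\cdot} - P_{k\cdot}\|^2/\|\hat P - P\|_F^2$ has mean at most one, with $0/0$ read as zero.
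By \eqref{eq:slices}, the third term equals
\begin{align*}
3d^2\Big\{\frac1n\sum_i\min_{k \le K_0}\|S_i - S_k\|^2 + \oP(1)\Big\}.
\end{align*}
The average has mean at most $\bbE\min_{k \le K_0}\|S_0 - S_k\|^2$, where $S_0$ is an independent slice.
Since $L^2[0,1]$ is separable, $S_0$ lies in the support of its law almost surely, and this mean tends to zero as $K_0 \to \infty$.
Using $\|\hat P - P\|_F = \oP(d)$ once more, and then \eqref{eq:within} and \eqref{eq:slices}, we conclude that
\begin{align} \label{eq:cells}
\|(I-H)P\|_F = \oP(d), \qquad \sum_{i,i'}H_{ii'}\|S_i - S_{i'}\|^2 = \oP(n).
\end{align}

For Lipschitz $u$, part (i) follows from \eqref{eq:within} and \eqref{eq:cells}.
Bounded Lipschitz functions are dense in the $L^2$ space of the law of $S_i$.
Since $\|I-H\| \le 1$, approximation and Markov's inequality give the general case.

For (ii), let $M^0$ have rows $P_{i\cdot}/d_i$.
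By Lemma \ref{lem:graph},
\begin{align*}
\|M - M^0\| \le \frac{\|A - P\|}{\min_iN_i} + \|P\|\max_i\Big|\frac{1}{N_i} - \frac{1}{d_i}\Big| = \oP(1).
\end{align*}
Moreover, $|d_i - d_{i'}| \le \sqrt n\,\|P_{i\cdot} - P_{i'\cdot}\|$, $\|P_{i\cdot}\| \le \rho\sqrt n$, and $d_i \ge cd$.
These imply $\|M^0_{i\cdot} - M^0_{i'\cdot}\| \le C\|P_{i\cdot} - P_{i'\cdot}\|/d$.
By \eqref{eq:within} and \eqref{eq:cells}, $\|(I-H)M^0\|_F = \oP(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:eff}}

\noindent\textit{The local models.}
For small $|t|$, the function $q(x)(1+tx)$ is a density with mean $t$.
Let $F_t$ be its distribution function, and set $\Phi(t,x) \equiv F_t^{-1}(F_0(x))$.
By the implicit function theorem, $\Phi$ is smooth on the product of a closed interval around zero and the support of $q$.
Hence, uniformly in $x$,
\begin{align} \label{eq:Phi}
\Phi(t,x) = x + t\kappa(x) + O(t^2), \qquad \partial_t\Phi(t,x) = \kappa(x) + O(t)
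\end{align}
for a bounded function $\kappa$.
Since $\bbE\,\Phi(t,\epsilon_i) = t$, we have $\bbE\,\kappa(\epsilon_i) = 1$.

Abbreviate $\sigma_{ia} \equiv \sigma_a(S_i)$.
Under $\bbP_{n,h}$, give $U_i$ the density $1 + h\zeta_i$ and let
\begin{align*}
f_i(a,x) = m(a,x,S_i) + \sigma_{ia}\,\Phi\big(h\,t_i(a,x),\epsilon_i\big).
\end{align*}
The functions $t_i$ and $\zeta_i$ of $U_i$ depend on the target as follows, with all quantities evaluated in the base model.
\begin{center}
\begin{tabular}{lll}
Target & $t_i(a,x)$ & $\zeta_i$ \\ \hline
$\bar\tau^{\IND}$, $\tau^{\IND}$ & $\sqrt\rho\,g(U_i)\,\sigma_{ia}(x-p)/v$ & $0$ \\
$\bar\tau^{\DIR}$ & $n^{-1/2}(p_0\sigma_{i1} + p_1\sigma_{i0})(a-p)/v$ & $0$ \\
$\tau^{\DIR}$ & $n^{-1/2}\sigma_{ia}(a-p)/v$ & $n^{-1/2}\{\mu_i(1) - \mu_i(0) - \tau^{\DIR}\}$
\end{tabular}
\end{center}
All entries tend to zero uniformly, so the models are defined for each $h$ once $n$ is large.
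As $\Phi(t,\cdot)$ preserves the support of $q$ and the slope of $t_i(a,\cdot)$ tends to zero, the stated bounds on $f_i$ and its derivatives hold.
A quantile transformation makes $U_i$ uniform again.
It only reparametrizes the graphon, which then satisfies Assumption \ref{as:network} with $c_g/2$ in place of $c_g$.

\medskip\noindent\textit{The likelihood ratio.}
We allow the estimator to observe $U = (U_1,\dots,U_n)$ as well.
Let
\begin{align*}
\tilde\epsilon_i \equiv \{Y_i - m(W_i,\bar W_i,S_i)\}/\sigma_{iW_i}, \qquad t_i \equiv t_i(W_i,\bar W_i).
\end{align*}
Given $(U,A,W)$, the $\tilde\epsilon_i$ are independent with densities $q(x)(1 + ht_ix)$.
The likelihood ratio of $(U,A,W,Y)$ with respect to $\bbP_{n,0}$ is therefore $\prod_i(1 + h\zeta_i)(1 + ht_i\tilde\epsilon_i)$.
We claim that, under $\bbP_{n,0}$, its logarithm equals
\begin{align} \label{eq:lan}
h\Delta_n - \tfrac12h^2V + \oP(1), \qquad \text{where } \Delta_n \equiv \sum_i(\zeta_i + t_i\tilde\epsilon_i) \overset{d}{\to} N(0,V).
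\end{align}
For the direct effects, the summands are IID, centred, and of order $n^{-1/2}$, with total variance $V$, and $\zeta_i$ is uncorrelated with $t_i\tilde\epsilon_i$.
Taylor's theorem then gives \eqref{eq:lan}.
For the indirect effects, Lemma \ref{lem:graph} gives $\sum_it_i^2 = (1 + \oP(1))Q_n \to V$, with $Q_n$ as in \eqref{eq:Qn}, and $\max_i|t_i| \le C\sqrt\rho$.
Given $(U,A,W)$, Chebyshev's inequality yields $\sum_it_i^2\tilde\epsilon_i^2 \to V$, and Lindeberg's theorem yields the limit of $\Delta_n$.
Again \eqref{eq:lan} follows, and with it contiguity.

\medskip\noindent\textit{The shift in the target.}
We exhibit a function $T_n$ of $(U,A,W,Y)$, not depending on $h$, such that
\begin{align} \label{eq:shift}
r_n(\tau_n - T_n) \to hV \quad \text{in $\bbP_{n,h}$-probability.}
\end{align}

For the two population effects, let $T_n$ be the value of the target at $h = 0$.
Under $\bbP_{n,h}$, $\bbE[f_i(a,x) \mid U_i] = m(a,x,S_i) + h\sigma_{ia}t_i(a,x)$.
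Substituting this into the definitions gives $\tau^{\IND} = T_n + h\sqrt\rho\,V^{\IND}$ in the first row of the table and $\tau^{\DIR} = T_n + hn^{-1/2}V^* + O(1/n)$ in the third.

For $\bar\tau^{\IND}$, let $T_n$ be the indirect effect of the schedule $m(W_i,\bar W_i,S_i)$.
By \eqref{eq:Phi}, the derivative of $f_i - m$ in $x$ equals $h\sqrt\rho\,g(U_i)\sigma_{ia}^2\kappa(\epsilon_i)/v + O(\rho)$, uniformly in $x$.
The indirect effect is linear in the schedule, so the mean value theorem gives
\begin{align*}
\bar\tau^{\IND} - T_n = \frac{h\sqrt\rho}{nv}\sum_ig(U_i)(p_1\sigma_{i1}^2 + p_0\sigma_{i0}^2)\kappa(\epsilon_i) + O(\rho).
\end{align*}

For $\bar\tau^{\DIR}$, let $T_n$ be the direct effect of that same schedule plus $n^{-1}\sum_i(\sigma_{i1} - \sigma_{i0})\tilde\epsilon_i$.
Here $t_i(a,x) = t_i(a)$ does not depend on $x$, and
\begin{align*}
\bar\tau^{\DIR} - T_n
&= \frac1n\sum_i\sigma_{i,1-W_i}\big\{\Phi(ht_i(1),\epsilon_i) - \Phi(ht_i(0),\epsilon_i)\big\} \\
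&= \frac{h}{vn^{3/2}}\sum_i\sigma_{i,1-W_i}(p_0\sigma_{i1} + p_1\sigma_{i0})\kappa(\epsilon_i) + O(1/n).
\end{align*}
In model \eqref{eq:locscale}, $V^{\DIR} = \bbE[(p_0\sigma_{i1} + p_1\sigma_{i0})^2]/v$.
The law of large numbers now gives \eqref{eq:shift} in the last two cases.

\medskip\noindent\textit{Conclusion.}
Since $\ell$ is bounded and Lipschitz, \eqref{eq:shift} lets us replace $r_n(\hat\tau_n - \tau_n)$ in \eqref{eq:lam} by $r_n(\hat\tau_n - T_n) - hV$.
Thus $r_n(\hat\tau_n - T_n)$ is an estimator of $hV$.
The local asymptotic minimax theorem \citep[Theorem 3.11.5]{vdv1996} states that, in experiments satisfying \eqref{eq:lan}, the local minimax risk for a linear parameter $\beta h$ is at least $\bbE\,\ell(N(0,\beta^2/V))$.
Taking $\beta = V$ proves \eqref{eq:lam}.

For the estimators \eqref{eq:estimators}, the expansions \eqref{eq:expind}, \eqref{eq:expdir}, and \eqref{eq:exppop} give $r_n(\hat\tau - T_n) = \Delta_n + \oP(1)$ under $\bbP_{n,0}$.
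For the indirect effects, this also uses $\max_i|d\,g(U_i)/N_i - 1| = \oP(1)$ and, in the population case, $\bar\tau^{\IND} - \tau^{\IND} = \oP(\sqrt\rho)$.
By Le Cam's third lemma, $r_n(\hat\tau - T_n) \overset{d}{\to} N(hV,V)$ under $\bbP_{n,h}$.
Hence $r_n(\hat\tau - \tau_n) \overset{d}{\to} N(0,V)$ for every $h$, and equality holds in \eqref{eq:lam}.
\qed

\end{document}
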